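\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{subsection}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\ag}{\widehat{\mathfrak g}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\epsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\no}[1]{{:}#1{:}}

\begin{document}

\title[Drinfeld--Sokolov reduction and deformed W--algebras]{Drinfeld--Sokolov reduction for affine quantum groups and the Frenkel--Reshetikhin W--algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
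We construct a Drinfeld--Sokolov BRST operator for the affine quantum group $U_h(\ag)$, for every simple Lie algebra $\g$ and every level $k$. Its cohomology on $\g$--integrable modules of category $\mathcal O$ is concentrated in degree zero. At noncritical level the reduction takes Wakimoto modules to Fock modules, and their screening operators to those of Frenkel and Reshetikhin. For irrational $k$ the reduced vacuum representation is the vacuum representation of the Frenkel--Reshetikhin algebra ${\bf W}_{q,t}(\g)$ with $t=q^{k+r^\vee h^\vee}$, and this algebra is a flat deformation of $W_k(\g)$. In rank at least two our constraints differ from Sevostyanov's Coxeter currents by a quantum correction, and we show that a correction is necessary.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra. Feigin and Frenkel \cite{FF1} gave two descriptions of the W--algebra $W_k(\g)$. It is the Drinfeld--Sokolov cohomology of the vacuum representation of the affine Lie algebra $\ag$. For generic $k$ it is also the common kernel of the screening operators on a Fock space. Wakimoto modules connect the two descriptions.

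Each description has been deformed. Deformed screening operators were found in type $A$ in \cite{SKAO,AKOS,FF2}, and Frenkel and Reshetikhin \cite{FR} used their generalization to define an algebra ${\bf W}_{q,t}(\g)$ for every $\g$. The reduction was deformed at the Poisson level in \cite{FRS,SS}, and for $U_q(\widehat{\mathfrak{sl}}_2)$ by Kryukov \cite{Kr}.

Sevostyanov \cite{S2} defined a reduction of $U_h(\ag)$ for every $\g$, using the Coxeter realizations of \cite{S1}. His main theorem says that, for generic $k$, the cohomology of the vacuum representation lies in degree zero and is resolved by the reductions of Wakimoto modules. He computed the resulting screening operator for $\mathfrak{sl}_2$ and found that of the $q$--Virasoro algebra. He left open the relation of ${\bf W}_{q,t}(\g)$ to quantum groups in general. To our knowledge this question has stayed open; compare the introduction of \cite{BBF}.

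We answer it here for all $\g$. Put $q=e^h$ and $t=q^{k+g}$, where $-g=-r^\vee h^\vee$ is the critical level.

\begin{main}
For every $k\in\C$ the currents $e_i(u)$ defined by \eqref{left} and \eqref{E} admit a BRST operator $Q_h$ deforming the Drinfeld--Sokolov differential. Its cohomology $H_h^\bullet$ has the following properties.

{\rm(a)} Let $M$ be a module of category $\mathcal O_k$ such that $M/hM$ is $\g$--integrable. Then $H^n_h(M)=0$ for $n\ne0$, and $H_h^0(M)$ is a flat deformation of the Drinfeld--Sokolov reduction of $M/hM$.

{\rm(b)} Let $k\neq-g$. The reduction of a Wakimoto module $W_h(\lambda)$ is a Fock module $\pi_\lambda$ over the Heisenberg algebra of \cite{FR}. The screening operators of $W_h(0)$ induce the operators $S_i^-$ of \cite{FR}, up to units. The reduction of the vacuum representation $V_h(0)$ embeds in $\bigcap_i\ker S_i^-$.

{\rm(c)} Let $k\notin\Q$. Then $H_h^0(V_h(0))=\bigcap_i\ker S_i^-$, and this space has a resolution by Fock modules indexed by the Weyl group. It is generated from the vacuum vector by the fields of ${\bf W}_{q,t}(\g)$. Every field of $W_k(\g)$ lifts to a field of ${\bf W}_{q,t}(\g)$.
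\end{main}

The last assertion also adds to what is known about ${\bf W}_{q,t}(\g)$ itself. The conformal limit is stated in \cite[Sect.~4.1]{FR} by comparing definitions. That comparison shows that limits of deformed fields lie in $W_k(\g)$, but not that all of $W_k(\g)$ is obtained. Explicit fields have been constructed in many cases; see \cite{KP,As} and the references there. Our argument is uniform in $\g$.

The idea of correcting the Drinfeld currents by exponentials of Cartan currents comes from \cite{S1}; see also \cite{DF}. There the correction is chosen so that the algebra of constraints has a character. Semi--infinite cohomology, however, pairs an algebra $A$ with the commutant $A^\sharp$ of its semiregular module \cite{Ark}, so it is $A^\sharp$ that needs a character. We compute $A^\sharp$ and choose the correction accordingly. For $\mathfrak{sl}_2$ the two choices agree. In higher rank the Coxeter currents admit no BRST operator (Proposition \ref{nogo}). For this reason we do not use the results of \cite{S2}, although we follow its scheme, which goes back to \cite{FF1}.

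Along the way we obtain Wakimoto modules and screening operators for all $\g$, in terms of a current version of Kashiwara's $q$--bosons \cite{Ka}. Bosonic formulas for $\mathfrak{sl}_N$ are given in \cite{AOS}.

Our results have three limitations. The parameter $h$ is formal, except in Corollary \ref{char}. The operator $Q_h$ is constructed order by order in $h$ and not by a closed formula. Finally, we compare the two constructions on the vacuum representation and on Fock modules; we do not identify a completed Hecke algebra with the algebra of Fourier coefficients of ${\bf W}_{q,t}(\g)$.

Section 1 collects background material. Section 2 constructs Wakimoto modules and determines $A^\sharp$. Section 3 constructs $Q_h$, and Section 4 computes its cohomology.

\section{Generalities on current algebras}

\subsection{Notation}

Let $(c_{ij})$ be the Cartan matrix of $\g$, of rank $l$. Put $(\alpha_i,\alpha_j)=b_{ij}=d_ic_{ij}$, with coprime positive integers $d_i$. Levels are measured with respect to this form. The critical level is then $-g$, where $g=(\rho,\delta)=r^\vee h^\vee$ and $r^\vee=\max d_i$.

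All gradings are by the affine root lattice. A weight $\mu_0+n\delta$ has a finite part $\mu_0$, a loop degree $n$ and a height. Currents are written $e(u)=\sum_n e_nu^{-n}$, where $e_n$ has loop degree $n$, and $\delta(z)=\sum_n z^n$.

Put $R=\C[[h]]$, $q=e^h$, $q_i=q^{d_i}$, $\e=q-q^{-1}$ and $[n]=(q^n-q^{-n})/\e$. A bar denotes reduction modulo $h$. A \emph{graded module} is a direct sum of $h$--adically complete weight spaces which vanish in large heights. It is \emph{flat} if these spaces are topologically free. We use two standard facts, both proved by successive approximation.

\begin{lemma}\label{flat}
{\rm(a)} If a map from a complete module to a flat one is injective (bijective) modulo $h$, then it is injective (bijective) and its source is flat.

{\rm(b)} Let $C$ be a complex of flat modules such that $\bar C$ has cohomology only in degree $0$. Then $C$ is the sum of a contractible complex and of $H^0(C)$. This module is flat, with reduction $H^0(\bar C)$.
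\end{lemma}

\subsection{Semiregular bimodule}

Let $L\n=\n[z,z^{-1}]$, where $\n\subset\g$ is the positive nilpotent subalgebra. Put $\n^+=\n[z]$, $\n^-=z^{-1}\n[z^{-1}]$, $U=U(L\n)$ and $U^\pm=U(\n^\pm)$. Let $\widehat U=\bigoplus_\mu\varprojlim_N(U/UU^+_{>N})_\mu$, where $U^+_{>N}$ is the part of height greater than $N$.

Let $S$ be the Fock module of the $\beta\gamma$--system of $\n$, with vacuum $v_0$. Its weight spaces are finite--dimensional, and its weights are sums of negative affine roots. It carries two commuting actions of $L\n$, with generators $e_i^L(u)$ and $e_i^R(u)$. There are currents $\gamma_i(w)$ and operators $\bar D_{j,r}$ such that, for $e=e^L$ and for $e=e^R$,
\[
[e_j(u),\gamma_i(w)]=\delta_{ij}\delta(w/u),\qquad [\bar D_{j,r},e_i(u)]=b_{ji}u^re_i(u).
\]

Let $\Lambda=\bigoplus\Lambda^j$ be the Fock module of the ghosts. The heights in $\Lambda^j$ are at most $-|j|$. Introduce variables $\xi_i$ of weight $\alpha_i-\delta$ and put $Q(\xi)=Q_{\rm st}+\sum_i\xi_i\psi^*_{\alpha_i,1}$, where $Q_{\rm st}$ is the semi--infinite differential of $L\n$. Setting all $\xi_i=1$ gives the Drinfeld--Sokolov differential $Q$. We write $H_{DS}$ for its cohomology.

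\begin{proposition}[\cite{Fr,Vo,Ar1}; see {\cite[Sect.~3]{AF}}]\label{S}
The space $S$ is the semiregular bimodule of $L\n$. In particular:

{\rm(a)} For either action and any graded space $Y$ bounded above in height, $S\otimes Y$ is induced from the $\n^+$--module $(U^+)^*\otimes Y$. It is also coinduced from the $\n^-$--module $U^-\otimes Y$. Hence ${\rm Ext}^n(S,S)=0$ for $n>0$, in every weight.

{\rm(b)} The graded commutant of either action is $\widehat U$, acting through the other one.

{\rm(c)} The cohomology of $Q(\xi)$ on $S\otimes\Lambda\otimes\C[\xi]$, formed with the left action, is $\C[\xi]$ in degree $0$. On it $e_i^R(u)$ acts by $\pm\xi_iu$. The same holds with all $\xi_i=1$.
\end{proposition}

The sign in (c) depends on conventions and plays no role.

\begin{proposition}\label{W}
{\rm(a) (\cite{FG,Ar2})} At any level, $H^n_{DS}(M)=0$ for $n\ne0$ and every $\g$--integrable $\ag$--module $M$ of category $\mathcal O$.

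{\rm(b) (\cite[Sect.~3.1]{AF})} At any level, the map from the vacuum module to the Wakimoto module of weight $0$ is injective on $H^0_{DS}$.

{\rm(c) (\cite[Sect.~3.2]{AF})} The part of loop degree $0$ of a Wakimoto module is a contragredient Verma module over $\g$. For $k\notin\Q$ and integral highest weight, the Wakimoto module is induced from this part.

{\rm(d) (\cite{KK})} For generic highest weight and level, the Wakimoto module is irreducible and is a Verma module.
\end{proposition}

\subsection{Affine quantum groups}

Let $B_r=B_{-r}$ be the symmetric matrix $([rb_{ij}]/r)$, and put $B_0=(b_{ij})$. These matrices are invertible over $R$. We use Drinfeld's realization of $U_h=U_h(\ag)$ at level $k$ \cite{Be,Da}, with the Cartan modes multiplied by $[d_i]q^{k|r|/2}$. The generators are currents $x_i(u)$, $x_i^-(u)$ and elements $H_{i,r}$. The only nonzero commutators among the $H_{i,r}$ are those in the first line below:
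\begin{gather}
[H_{i,r},H_{j,-r}]=B_{r,ij}\,(q^{2kr}-1)/\e\qquad(r>0),\notag\\
[H_{i,r},x_j(u)]=B_{r,ij}u^rx_j(u),\qquad [H_{i,r},x^-_j(u)]=-q^{k|r|}B_{r,ij}u^rx^-_j(u),\label{cartan}\\
[x_i(u),x_j^-(v)]=\frac{\delta_{ij}}{q_i-q_i^{-1}}\bigl(\delta(q^kv/u)\psi_i^+(u)-\delta(q^{-k}v/u)\psi_i^-(u)\bigr).\label{cross}
\end{gather}
Here $\psi_i^\pm(u)=q^{\pm H_{i,0}}\exp(\pm\e\sum_{r>0}H_{i,\pm r}u^{\mp r})$. In addition
\begin{gather}
(u-q^{b_{ij}}v)x_i(u)x_j(v)=(q^{b_{ij}}u-v)x_j(v)x_i(u),\label{quad}\\
\mathop{\rm Sym}_{u_1,\dots,u_m}\sum_{s=0}^m(-1)^s\binom ms_{q_i}x_i(u_1)\cdots x_i(u_s)\,x_j(v)\,x_i(u_{s+1})\cdots x_i(u_m)=0,\label{serre}
\end{gather}
where in \eqref{serre} $i\neq j$ and $m=1-c_{ij}$. A tilde will denote the substitution $q\mapsto q^{-1}$. The currents $x_i^-(u)$ satisfy the tilde versions of \eqref{quad} and \eqref{serre}.

The algebra $U_h$ is a flat deformation of $U(\ag)$ at level $k$ and has a triangular decomposition. Let $\mathcal O_k$ be the category of flat graded $U_h$--modules with weight spaces of finite rank, in which $H_{i,0}$ acts in weight $\mu$ by $(\lambda+\mu,\alpha_i)$ for some $\lambda\in\mathfrak h^*$.

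Let $\mathcal F$ be the free algebra on the $x_{i,n}$, completed in each weight. Let $J$ be the closed ideal generated by \eqref{quad} and \eqref{serre}, and put $A=\mathcal F/J$. Then $\bar A=U$ by \cite{En}. By Lemma \ref{flat}, $A$ is flat and embeds in $U_h$. The derivations $x_j(u)\mapsto\delta_{ij}u^rx_j(u)$ preserve $J$ and $\tilde J$.

Put $\varphi_{ij}(z)=(q^{b_{ij}}-z)/(1-q^{b_{ij}}z)\in1+hR[[z]]$, so that $\tilde\varphi_{ij}=\varphi_{ij}^{-1}$. For $f=x_{j_1}(u_1)\cdots x_{j_n}(u_n)$, let $f_a$ be $f$ with the $a$-th factor omitted, and define
\begin{align*}
\partial_i^+(w)f&=\sum_{a:\,j_a=i}\delta(w/u_a)\prod_{c>a}\varphi_{ij_c}(u_c/w)\,f_a,\\
\partial_i^-(w)f&=\sum_{a:\,j_a=i}\delta(w/u_a)\prod_{c<a}\varphi_{ij_c}(w/u_c)\,f_a.
\end{align*}

\begin{lemma}\label{der}
The coefficients of $\partial_i^\pm(w)$ preserve $J$, and those of $\tilde\partial_i^\pm(w)$ preserve $\tilde J$.
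\end{lemma}

\begin{proof}
Relations \eqref{cartan} and \eqref{cross} give
\begin{equation}\label{comm}
(q_i-q_i^{-1})[f,x_i^-(v)]=(\partial_i^+(q^kv)f)\,\psi_i^+(q^kv)-\psi_i^-(q^{-k}v)\,\partial_i^-(q^{-k}v)f.
\end{equation}
For $f\in J$ the left side vanishes in $U_h$. The two terms on the right contain $q^{H_{i,0}}$ and $q^{-H_{i,0}}$ respectively. By the triangular decomposition they vanish separately. Since $\psi_i^\pm$ are invertible, the first claim follows. The second is its tilde version.
\end{proof}

\subsection{Twisted current algebras}

A \emph{twist} is a matrix $\eta$ of series $\eta_{ij}(z)\in1+hR[[z]]$. An \emph{$A^\eta$--module} is a graded module with currents $e_i(u)$ for which \eqref{quad} and \eqref{serre} hold after the substitution
\[
x_{j_1}(u_1)\cdots x_{j_n}(u_n)\ \longmapsto\ \prod_{a<c}\eta_{j_aj_c}(u_c/u_a)\;e_{j_1}(u_1)\cdots e_{j_n}(u_n).
\]
Each coefficient of these relations is a finite sum on each weight space. We define $\tilde A^\eta$--modules in the same way, using the tilde versions of \eqref{quad} and \eqref{serre} but the same $\eta$.

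Let $P_N$ be the universal $A^\eta$--module generated by a vector of weight $0$ and having heights at most $N$. Then $\mathcal A^\eta=\bigoplus_\mu\varprojlim_N(P_N)_\mu$ is an algebra of series in the $e_{i,n}$, and it acts on every $A^\eta$--module.

\begin{lemma}\label{twist}
Suppose that $X$ is a flat $A^\eta$--module and that $\bar X$ is $S$ with one of its two actions. Then the $P_N$ are flat, $\mathcal A^\eta$ has reduction $\widehat U$, and $\mathcal A^\eta$ acts faithfully on $X$.

If currents $e'_i(u)$ on $X$ commute with the $e_j(v)$ and reduce to the generators of the other action, then their graded commutant is $\mathcal A^\eta$. The same statements hold for $\tilde A^\eta$.
\end{lemma}

\begin{proof}
Since $\bar\eta=1$, we have $\bar P_N=U/UU^+_{>N}$. Let $X_{\ge-N}$ be the part of $X$ of height at least $-N$, and consider the map $P_N\to\Hom_R(X_{\geq-N},X)$ given by the action. It is injective modulo $h$, because $S=U\otimes_{U^+}(U^+)^*$. Lemma \ref{flat} gives the first three claims.

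An operator commuting with the $e_i'(u)$ reduces to an element of $\widehat U$, by Proposition \ref{S}(b). Subtract a lift of this element to $\mathcal A^\eta$, divide by $h$, and repeat.
\end{proof}

\section{Wakimoto modules over affine quantum groups}

\subsection{Deformation of the semiregular module}

\begin{proposition}\label{Sh}
The left action of $U$ on $S$ lifts to a flat graded $A$--module $S_h$. Every homogeneous derivation $A\to\End S_h$ is inner. The graded commutant $A^\sharp$ of $A$ is flat and has reduction $\widehat U$.
\end{proposition}

\begin{proof}
The obstructions to lifting the action lie in ${\rm Ext}^2(S,S)$. Those to lifting an endomorphism, or to making a derivation inner, lie in ${\rm Ext}^1(S,S)$. Both groups vanish by Proposition \ref{S}.
\end{proof}

We shall use repeatedly the following consequence.

\smallskip
$(*)$ \emph{A homogeneous element of $A^\sharp$ vanishes unless the finite part of its weight is a sum of positive roots or zero. In the latter case the element is a scalar.}
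\smallskip

For $r\ne0$ there is therefore a unique operator $D_{i,r}$ of weight $r\delta$ on $S_h$ with $[D_{i,r},x_j(u)]=B_{r,ij}u^rx_j(u)$. Let $D_{i,0}$ act in weight $\mu$ by $(\mu,\alpha_i)$. By $(*)$, the only nonzero commutators among these operators are scalars $C_{r,ij}=[D_{i,r},D_{j,-r}]$, $r>0$. Put $C_0=0$.

Define $\Psi_i^\pm(w)$ by the formula for $\psi_i^\pm(w)$, with $D$ in place of $H$. By Lemma \ref{der}, the maps $f\mapsto(\partial_i^+(w)f)\Psi_i^+(w)$ and $f\mapsto\Psi_i^-(w)\partial_i^-(w)f$ are derivations of $A$. Hence there are unique currents $\gamma_i^\pm(w)$, of finite weight $-\alpha_i$, such that
\begin{equation}\label{gamma}
[x_j(u),\gamma_i^\pm(w)]=\delta_{ij}\delta(w/u)\Psi_i^\pm(w).
\end{equation}
By uniqueness, both reduce to $\gamma_i(w)$. Put $B_r'=B_r+\e C_r$. For $r>0$ we have
\begin{equation}\label{Dgamma}
\begin{aligned}
{}[D_{j,r},\gamma_i^+(w)]&=-B_{r,ji}w^r\gamma_i^+(w),&[D_{j,-r},\gamma_i^+(w)]&=-B'_{r,ij}w^{-r}\gamma_i^+(w),\\
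[D_{j,r},\gamma_i^-(w)]&=-B'_{r,ji}w^r\gamma_i^-(w),&[D_{j,-r},\gamma_i^-(w)]&=-B_{r,ij}w^{-r}\gamma_i^-(w).
\end{aligned}
\end{equation}
Indeed, in each identity the two sides have the same commutator with $A$, so $(*)$ applies.

\begin{proposition}\label{y}
There are currents $y_i(u)$ in $A^\sharp$ reducing to $e_i^R(u)$, an element $\kappa\in R$, and units $z_i\in R$, such that for $r\geq0$
\begin{gather}
C_r=B_r(q^{2\kappa r}-1)/\e,\label{C}\\
[D_{j,r},y_i(u)]=B_{r,ji}u^ry_i(u),\qquad[D_{j,-r},y_i(u)]=q^{2\kappa r}B_{r,ji}u^{-r}y_i(u),\label{Dy}\\
y_j(u)\gamma_i^+(w)-\tilde\varphi_{ij}(u/w)\gamma_i^+(w)y_j(u)=\delta_{ij}\delta(w/u),\label{y+}\\
\tilde\varphi_{ij}(q^{2\kappa}w/u)y_j(u)\gamma_i^-(w)-\gamma_i^-(w)y_j(u)=\delta_{ij}z_i\,\delta(q^{2\kappa}w/u).\label{y-}
\end{gather}
\end{proposition}

\begin{proof}
Each space $A^\sharp_{\alpha_i+n\delta}$ has rank one. The commuting operators $\ad D_{j,r}$ act on the sum of these spaces, and $\ad D_{i,1}$ is invertible there. Choose a lift $y_{i,0}$ of $e^R_{i,0}$ and put $y_{i,n}=(b_{ii}^{-1}\ad D_{i,1})^ny_{i,0}$. Then
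\[
[D_{j,r},y_i(u)]=\sigma_{r,ji}u^ry_i(u)
\]
for some $\sigma_{r,ji}\in R$ congruent to $b_{ji}$ modulo $h$.

It follows that there are series $\phi^\pm_{ij}\in1+hR[[z]]$ with
\[
y_j(u)\Psi_i^+(w)=\phi^+_{ij}(u/w)\Psi_i^+(w)y_j(u),\qquad \Psi_i^-(w)y_j(u)=\phi_{ij}^-(w/u)y_j(u)\Psi_i^-(w).
\]
Let $Z^+$ and $Z^-$ be the left sides of \eqref{y+} and \eqref{y-}, with $\phi^+_{ij}(u/w)$ and $\phi^-_{ij}(w/u)$ as the scalar factors. By \eqref{gamma} they commute with $A$. By $(*)$ they vanish for $i\ne j$. For $i=j$ they are scalar series in $w/u$, congruent to $\delta(w/u)$.

Take $i=j$ and apply $\ad D_{i,1}$. This shows that each of $Z^\pm$ is killed by a linear form in $u,w$ congruent to a nonzero multiple of $u-w$. So each is a unit times $\delta(w/\theta u)$, for some $\theta\equiv1$. Rescaling $y_i$ and its argument, we arrange that $Z^+=\delta(w/u)$. Then $Z^-=z_i\delta(w/\theta_iu)$.

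Now apply $\ad D_{j,\pm r}$ to $Z^+$ and $Z^-$, and use \eqref{Dgamma}. For $r>0$ we obtain
\[
\sigma_{r,ji}=B_{r,ji}=B'_{r,ji}\theta_i^r,\qquad \sigma_{-r,ji}=B'_{r,ij}=B_{r,ij}\theta_i^{-r}.
\]
Thus $B_{r,ij}\theta_i^{-r}=B'_{r,ij}=B_{r,ij}\theta_j^{-r}$. The Dynkin diagram is connected, so all the $\theta_i$ are equal. Writing $\theta_i=q^{-2\kappa}$ gives \eqref{C} and \eqref{Dy}. These in turn give the stated values of $\phi^\pm_{ij}$.
\end{proof}

\subsection{Wakimoto modules}

In this subsection we allow $k\in R$. Put $\tau_r=(q^{2kr}-q^{2\kappa r})/\e$. Consider the Heisenberg algebra with relations $[a_{i,r},a_{j,-r}]=\tau_rB_{r,ij}$ for $r>0$. Let $\pi_\lambda=R[a_{i,-r}]_{r>0}\,v_\lambda$ be its Fock module, on which $a_{i,0}=(\lambda,\alpha_i)$. Define $\Lambda_i^\pm(w)$ by the formula for $\psi_i^\pm(w)$, with $a$ in place of $H$.

\begin{theorem}\label{wak}
The action of $A$ on $S_h$ and the formulas $H_{i,r}=D_{i,r}+a_{i,r}$,
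\[
x_i^-(v)=\frac{\gamma_i^+(q^kv)\Lambda_i^+(q^kv)-\gamma_i^-(q^{-k}v)\Lambda_i^-(q^{-k}v)}{q_i-q_i^{-1}}
\]
make $W_h(\lambda)=S_h\otimes\pi_\lambda$ a $U_h$--module of level $k$. Its reduction is the Wakimoto module of highest weight $\lambda$.
\end{theorem}

\begin{proof}
The numerator is divisible by $h$, since $\bar\gamma_i^+=\bar\gamma_i^-$. The relations among the $H_{i,r}$, as well as \eqref{cartan} and \eqref{cross}, follow from \eqref{gamma}, \eqref{Dgamma} and \eqref{C}.

It remains to show that every $f\in\tilde J$, evaluated on the $x_i^-$, acts by zero. We use induction on the number of letters in $f$. The formula for $[x_i(u),f]$ analogous to \eqref{comm} uses only \eqref{cartan} and \eqref{cross}. By the argument of Lemma \ref{der}, it expresses this commutator through shorter elements of $\tilde J$. Hence $f$ commutes with $A$. Its matrix elements with respect to $\pi_\lambda$ then vanish by $(*)$.

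Modulo $h$, the operators $D_{i,r}$ and $x_i^-(v)$ are determined by their commutators with $L\n$, by the classical form of $(*)$. So they are the operators of the Wakimoto module.
\end{proof}

\begin{proposition}\label{kappa}
$\kappa=-g$.
\end{proposition}

\begin{proof}
The quantum Casimir operator $\Omega$ \cite{Dr} acts on $W_h(\lambda)$ and commutes with $U_h$. On a singular vector of affine weight $\mu$ it acts by $q^{(\mu,\mu+2\rho)}$. By $(*)$, $\Omega$ acts only on the factor $\pi_\lambda$. It therefore commutes with $a_{i,r}=H_{i,r}-D_{i,r}$, and so it is a scalar.

Take $k=\kappa$. Then $\tau_r=0$, so $a_{1,-1}$ commutes with $U_h$. Both $v_0\otimes v_\lambda$ and $v_0\otimes a_{1,-1}v_\lambda$ are singular, and their weights differ by $\delta$. The two eigenvalues of $\Omega$ have ratio $q^{2(\kappa+g)}$, which must equal $1$.
\end{proof}

\subsection{Relations among the right currents}

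\begin{theorem}\label{right}
The currents $y_i(u)$ satisfy the tilde versions of \eqref{quad} and \eqref{serre}.
\end{theorem}

\begin{proof}
Write $f(y)$ for the value of $f\in\mathcal F$ on the $y_i$. Let $\Theta_i^+(w)$ and $\Theta_i^-(w)$ be the automorphisms of $\mathcal F$ multiplying $x_j(u)$ by $\tilde\varphi_{ij}(u/w)$ and by $\tilde\varphi_{ij}(w/u)$ respectively. Their coefficients preserve $\tilde J$. Put $w'=q^{2\kappa}w$. Iterating \eqref{y+} and \eqref{y-} gives
\begin{align*}
f(y)\gamma_i^+(w)&=\gamma_i^+(w)\,(\Theta_i^+(w)f)(y)+(\tilde\partial_i^+(w)f)(y),\\
\gamma_i^-(w)f(y)&=(\Theta_i^-(w')f)(y)\,\gamma_i^-(w)-z_i(\tilde\partial_i^-(w')f)(y).
\end{align*}

Suppose that the theorem fails. Choose a finite weight $\nu\neq0$ of minimal height such that the space $I$ of operators $f(y)$, with $f\in\tilde J$ of finite weight $\nu$, is nonzero. By \eqref{Dy}, $I$ is stable under $\ad D_{j,r}$. By Lemma \ref{der} and minimality, the last terms of the two formulas vanish for such $f$. So for homogeneous $p\in I$ we have
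\begin{equation}\label{skew}
\begin{aligned}
p\,\gamma^+_{i,n}&=q^{-(\alpha_i,\nu)}\gamma^+_{i,n}\,p+\textstyle\sum_{s>0}\gamma^+_{i,n-s}\,p_s,\\
\gamma^-_{i,n}\,p&=q^{-(\alpha_i,\nu)}p\,\gamma^-_{i,n}+\textstyle\sum_{s>0}p_{-s}\,\gamma^-_{i,n+s}.
\end{aligned}
\end{equation}
Here $p_s\in I$, and its loop degree exceeds that of $p$ by $s$. Choose complex $k$ and $\lambda$ such that $\bar W_h(\lambda)$ and $\bar W_h(\lambda-\nu)$ are irreducible.

We first show that $I$ kills the part $S_h^0$ of loop degree $0$. If not, take $p\in I$ of maximal loop degree with $pS_h^0\ne0$. For $v\in S_h^0$, formulas \eqref{skew} give
\[
\gamma^\pm_{i,0}\,pv=q^{\pm(\alpha_i,\nu)}p\,\gamma_{i,0}^\pm v,\qquad \gamma^-_{i,n}\,pv=0\quad(n>0).
\]
By Theorem \ref{wak}, the map $v\otimes v_\lambda\mapsto pv\otimes v_{\lambda-\nu}$ is therefore a $U_h(\g)$--homomorphism from $S_h^0\otimes v_\lambda$ to $W_h(\lambda-\nu)$. Its image is killed by the $x_{i,1}$.

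Divide this map by the largest possible power of $h$ and reduce modulo $h$. The image is a nonzero $\g$--submodule killed by the $x_{i,1}$, hence by $z\g[z]$. By irreducibility it lies in loop degree $0$. We obtain a nonzero map between irreducible Verma modules over $\g$ of highest weights $\lambda$ and $\lambda-\nu$, which is impossible.

Now let $N\subset S_h$ be the common kernel of $I$. It is $h$--saturated and contains $v_0$. It is stable under $A$ and the $D_{j,r}$. By \eqref{skew} it is stable under $\gamma^+_{i,n}$, and also under $\gamma^-_{i,n}$ by descending induction on $n$. Thus $N\otimes\pi_\lambda$ is a nonzero saturated submodule of $W_h(\lambda)$. By irreducibility modulo $h$ it is the whole module. Hence $I=0$, a contradiction.
\end{proof}

\subsection{Screening operators and resolutions}

Let $k\in\C$ and $k\ne-g$, so that $\tau_r$ is a unit for $r>0$. Define $V_i(u):\pi_0\to\pi_{-\alpha_i}$ as the shift $v_0\mapsto v_{-\alpha_i}$ of highest vectors times
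\[
\exp\Bigl(-\sum_{r>0}\frac{a_{i,-r}}{\tau_r}u^r\Bigr)\exp\Bigl(\sum_{r>0}\frac{q^{-2gr}a_{i,r}}{\tau_r}u^{-r}\Bigr).
\]

\begin{proposition}\label{scr}
The constant term $\mathcal S_i$ of $y_i(u)\otimes V_i(u)$ is a $U_h$--homomorphism $W_h(0)\to W_h(-\alpha_i)$. It kills the highest vector and is nonzero modulo $h$.
\end{proposition}

\begin{proof}
The operator $\mathcal S_i$ commutes with $A$, and by \eqref{Dy} it commutes with the $H_{j,r}$. It kills the highest vector for reasons of weight. By \eqref{y+} it sends $\gamma^+_{i,0}v_0\otimes v_0$ to the highest vector.

By \eqref{cross}, the current $Z_j(v)=[\mathcal S_i,x_j^-(v)]$ commutes with $A$. By $(*)$ it vanishes for $j\ne i$, and $Z_i(v)$ acts only on the Fock factor. Its commutators with the $a_{j,r}$ are given by \eqref{cartan}, so it is determined by its matrix element between the highest vectors.

This matrix element vanishes because $x^-_{i,0}$ kills the highest vector of $W_h(0)$. Indeed, $\gamma_{i,0}^+v_0$ and $\gamma^-_{i,0}v_0$ lie in a weight space of rank one, and $x_{i,0}$ maps both to $v_0$. So they are equal.
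\end{proof}

For dominant integral $\lambda$, let $V_h(\lambda)$ be the Weyl module of level $k$. It is induced from the $U_h(\g)$--module deforming the irreducible $\g$--module of highest weight $\lambda$. Put $w\cdot\lambda=w(\lambda+\rho)-\rho$.

\begin{proposition}\label{bgg}
For $k\notin\Q$ there is a finite resolution
\[
0\to V_h(\lambda)\to W^0\to W^1\to\cdots,\qquad W^j=\bigoplus_{\ell(w)=j}W_h(w\cdot\lambda).
\]
For $\lambda=0$ the components of $W^0\to W^1$ are unit multiples of the $\mathcal S_i$.
\end{proposition}

\begin{proof}
For integral $\mu$, consider the canonical map from the part of loop degree $0$ of $W_h(\mu)$ to the contragredient Verma module over $U_h(\g)$. Consider also the canonical map to $W_h(\mu)$ from the module induced from this part. Both are isomorphisms modulo $h$ by Proposition \ref{W}(c), so both are isomorphisms. Since $U_h(\g)\cong U(\g)[[h]]$, the contragredient Bernstein--Gelfand--Gelfand resolution exists over $U_h(\g)$. Inducing it gives the required resolution.

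A homomorphism $W_h(0)\to W_h(-\alpha_i)$ preserving loop degree is determined by its restriction to loop degree $0$. Since the target there is a contragredient Verma module, it is determined by its restriction to the rank one space of weight $-\alpha_i$. Both the differential and $\mathcal S_i$ are nonzero modulo $h$, so they differ by a unit.
\end{proof}

\section{The BRST operator}

\subsection{Constraints}

Let $E_r$, $r\geq0$, be $l\times l$ matrices with entries in $hR$. Write $H_r$, $D_r$, $a_r$ for the columns with entries $H_{i,r}$, $D_{i,r}$, $a_{i,r}$. On any module of $\mathcal O_k$ put
\begin{equation}\label{left}
e_i(u)=x_i(u)\exp\Bigl(\sum_{r\geq0}(E_rH_r)_iu^{-r}\Bigr).
\end{equation}
Let $e_i^0(u)$ be the current on $S_h$ given by the same formula with $D_r$ in place of $H_r$. Define matrices $F_r$ and currents $e_i^\sharp(u)$ on $S_h$ by
\begin{equation}\label{F}
(B_r-E_rC_r)F_r=E_rB_r,\qquad e_i^\sharp(u)=\exp\Bigl(\sum_{r\geq0}(D_{-r}^\top F_r)_iu^r\Bigr)y_i(u).
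\end{equation}
Define twists $\eta$ and $\zeta$ by
\begin{equation}\label{etazeta}
\log\eta_{ij}(z)=-\sum_{r\geq0}(E_rB_r)_{ij}z^r,\qquad\log\zeta_{ij}(z)=\sum_{r\geq0}q^{-2gr}(B_rF_r)_{ij}z^r.
\end{equation}

\begin{lemma}\label{pair}
The currents $e_i(u)$, and also the $e_i^0(u)$, satisfy the relations of $A^\eta$. The currents $e_i^\sharp(u)$ satisfy those of $\tilde A^\zeta$. Their graded commutant is $\mathcal A^\eta$, acting through the $e_i^0(u)$.
\end{lemma}

\begin{proof}
In a product of currents $e_i$, move all the exponentials to the right. This produces the factor $\prod_{a<c}\eta_{j_aj_c}(u_c/u_a)^{-1}$. The product of the exponentials does not depend on the order of the currents. This proves the first claim.

For $e_i^\sharp$, move the exponentials to the left, and use \eqref{Dy}, Proposition \ref{kappa} and Theorem \ref{right}. Finally, $e_i^0(u)e_j^\sharp(v)$ equals $e_j^\sharp(v)e_i^0(u)$ times
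\[
\exp\sum_{r\ge0}(E_rC_rF_r-B_rF_r+E_rB_r)_{ij}(v/u)^r,
\]
which is $1$ by \eqref{F}. Now apply Lemma \ref{twist}.
\end{proof}

\begin{definition}
Fix a homogeneous basis of $\Lambda$. A \emph{BRST operator for $\eta$} is a sum $Q_h=\sum_{m\in\mathbb Z_{\ge0}^l}Q_m$ with the following properties. Each $Q_m$ is a matrix over $\mathcal A^\eta$ indexed by this basis, of ghost number $1$ and total weight $\sum_i m_i(\delta-\alpha_i)$. Moreover $Q_h^2=0$ and $\bar Q_h=Q$.
\end{definition}

In each column of $Q_h$ the heights of the entries tend to $+\infty$. So $Q_h$ acts on $M\otimes\Lambda$ for every $A^\eta$--module $M$, by finite sums.

Grade $M\otimes\Lambda$ by the \emph{conformal degree}, the linear function of the weight equal to $1$ on $\delta,\alpha_1,\dots,\alpha_l$. The operator $Q_h$ preserves this degree. Let $C(M)$ be the complex obtained by completing each homogeneous piece $h$--adically, and let $H_h^\bullet(M)$ be its cohomology.

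\begin{lemma}\label{HS}
For any BRST operator, $C(S_h)$ is the sum of a contractible complex and of $H^0_h(S_h)\cong R$. On this cohomology $e_i^\sharp(u)$ acts by $c_iu$, where $c_i$ is a unit.
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{S}(c) and Lemma \ref{flat}(b). The operator $e^\sharp_{i,n}$ commutes with $Q_h$ and has conformal degree $n+1$. So it acts by zero unless $n=-1$, and $e^\sharp_{i,-1}$ acts by $\pm1$ modulo $h$.
\end{proof}

\subsection{A character of the right currents}

From now on, except in Section \ref{cox}, we take
\begin{equation}\label{zeta}
\zeta_{ii}(z)=\frac{1-z}{1-q_i^{-2}z},\qquad\zeta_{ij}(z)=\tilde\varphi_{ij}(z)\ \ (i<j),\qquad\zeta_{ij}(z)=1\ \ (i>j).
\end{equation}
Write $\log\zeta_{ij}(z)=\sum_{r\geq0}\ell_{r,ij}z^r$. Solving \eqref{F} and \eqref{etazeta} with the help of \eqref{C}, we find
\begin{equation}\label{E}
F_r=q^{2gr}B_r^{-1}\ell_r,\qquad E_r=q^{2gr}\ell_r\Bigl(B_r+\frac{1-q^{2gr}}{\e}\,\ell_r\Bigr)^{-1}.
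\end{equation}

\begin{lemma}\label{chi}
The currents $\pm\xi_iu$ make $R[\xi]$ an $\tilde A^\zeta$--module.
\end{lemma}

\begin{proof}
It suffices to show that the functional
\[
x_{j_1}(u_1)\cdots x_{j_n}(u_n)\longmapsto\prod_{a<c}\zeta_{j_aj_c}(u_c/u_a)
\]
vanishes on $\tilde J$. Let $\tilde\partial_i$ be the constant term of $\tilde\partial_i^+(w)$. On words with $n_i$ letters of index $i$, consider the functional $\tilde\partial_l^{\,n_l}\cdots\tilde\partial_1^{\,n_1}$. It vanishes on $\tilde J$ by Lemma \ref{der}.

Its value is a sum over the orders in which the letters are removed. A pair $a<c$ contributes $\tilde\varphi_{j_aj_c}(u_c/u_a)$ if $a$ is removed first, and $1$ otherwise. For $j_a\neq j_c$ this is $\zeta_{j_aj_c}(u_c/u_a)$. For $j_a=j_c=i$ it is $\zeta_{ii}(u_c/u_a)$ times $(q_i^{-2}u-u')/(u-u')$, where $u$ is the variable removed first and $u'$ is the other one. We now use the identity \cite[III, (1.4)]{Ma}
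\[
\sum_{\sigma\in S_n}\prod_{a<c}\frac{s\,u_{\sigma(a)}-u_{\sigma(c)}}{u_{\sigma(a)}-u_{\sigma(c)}}=\prod_{m=1}^n\frac{1-s^m}{1-s}.
\]
For $s=q_i^{-2}$ its right side is a unit. All series are expanded in the same domain, so the two functionals differ by a unit.
\end{proof}

\subsection{Construction of the BRST operator}

The next proof is an obstruction argument for complexes, in the spirit of \cite{Lo}.

\begin{theorem}\label{brst}
The twist $\eta$ given by \eqref{etazeta} and \eqref{E} admits a BRST operator.
\end{theorem}

\begin{proof}
We work with flat $\tilde A^\zeta$--modules having heights at most $0$ and a commuting action of $\C[\xi]$. Morphisms have weight $0$. The module $R[\xi]$ of Lemma \ref{chi} is of this kind, and so are the modules $C^j=S_h\otimes\Lambda^j\otimes\C[\xi]$.

For a weight $\mu$ of height $-N\le0$, let $P^\mu$ be $P_N\otimes\C[\xi]$ shifted by $\mu$, where $P_N$ is formed for $\tilde A^\zeta$. It is flat by Lemma \ref{twist}, and it represents the functor $Y\mapsto Y_\mu$. Choose a resolution $(G,d_G)$ of $R[\xi]$ by completed direct sums of modules $P^\mu$.

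Then $\bar G$ is a projective resolution of $\C[\xi]$ among modules with heights at most $0$. By Proposition \ref{S}(c) there is a quasi--isomorphism $\bar f:\bar G\to(\bar C,Q(\xi))$. Put $K^j=G^{j+1}\oplus C^j$, and give $\bar K$ the differential of the cone of $\bar f$.

\emph{Step 1: the complex $\Hom^\bullet(\bar K,\bar C)$ is acyclic.} The terms of $\bar K$ are free over $U^-[\xi]$, their heights are at most $0$, and $\bar K$ is acyclic. Hence $\bar K$ is contractible over $U^-[\xi]$: split off the subcomplex generated in top height, and repeat. By Proposition \ref{S}(a),
\[
\Hom(\bar K^i,\bar C^j)=\Hom_{U^-[\xi]}\bigl(\bar K^i,\,U^-\otimes\Lambda^j\otimes\C[\xi]\bigr).
\]
So the part of the differential coming from $\bar K$ has a contracting homotopy $s$ which preserves $j$.

If ${\bf d}$ is the total differential, then ${\bf d}s+s{\bf d}=1+X$, where $X$ raises $j$ by one. Both $s$ and $X$ preserve the property of vanishing on all heights greater than $-N$. A morphism into $\bar C^j$ has this property as soon as $|j|\geq N$. Therefore the series $\sum_n(-X)^n\phi$ is finite on each vector of $\bar K$, for every $\phi\in\Hom^\bullet(\bar K,\bar C)$. The null--homotopic chain map $1+X$ is thus invertible, which proves the claim.

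\emph{Step 2: the differential lifts.} By Lemma \ref{pair}, a morphism $C^i\to C^j$ is the same as a homogeneous matrix over $\mathcal A^\eta$, indexed by the bases of $\Lambda^i$, $\Lambda^j$ and by the monomials in $\xi$. So every morphism $\bar C^i\to\bar C^j$ lifts. Morphisms $\bar G^i\to\bar C^j$ lift by the universal property of the $P^\mu$. Choose a lift
\[
d=\begin{pmatrix}-d_G&0\\ f&Q'\end{pmatrix}
\]
of the differential of $\bar K$.

Suppose that $d^2=h^no$ with $n\geq1$. Then $o$ maps $K$ into $C$ and commutes with $d$, so $\bar o$ is a cocycle in $\Hom^2(\bar K,\bar C)$. By Step 1, $\bar o={\bf d}\bar p$ for some morphism $p:K\to C$ of degree $1$. Then $(d-h^np)^2\equiv0\pmod{h^{n+1}}$. In the limit we obtain $Q'$ with $Q'^2=0$ and $\bar Q'=Q(\xi)$.

Write $Q'=\sum_m\xi^mQ_m$ and put $Q_h=\sum_m Q_m$. Since $\mathcal A^\eta$ acts faithfully on $S_h$, the identity $Q_h^2=0$ holds over $\mathcal A^\eta$.
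\end{proof}

\subsection{Coxeter realizations}\label{cox}

Up to constant factors, the currents of \cite{S1,S2} have the following twist. Choose an ordering of the simple roots. Then $\eta_{ii}(z)=(1-z)/(1-q_i^2z)$. For $i\ne j$, $\eta_{ij}(z)=(1-q^{-b_{ij}}z)/(1-q^{b_{ij}}z)$ if $i$ precedes $j$, and $\eta_{ij}=1$ otherwise. For $\mathfrak{sl}_2$, formula \eqref{E} gives $E_rB_r=(1-q^{2r})/r$ for $r>0$, which is this twist.

\begin{proposition}\label{nogo}
If $l\geq2$, the Coxeter twist admits no BRST operator.
\end{proposition}

\begin{proof}
Define $E_r$, $F_r$ and $\zeta$ from $\eta$ by \eqref{etazeta} and \eqref{F}, and suppose that $Q_h$ exists. By Lemma \ref{HS}, the currents $c_iu$ satisfy the relations of $\tilde A^\zeta$. Hence
\[
(u-q_i^{-2}v)\zeta_{ii}(v/u)=(q_i^{-2}u-v)\zeta_{ii}(u/v).
\]
Comparing the powers of $u$ and $v$ on the two sides shows that both are a multiple of $u-v$. So the coefficient of $z$ in $\log\zeta_{ii}$ is $q_i^{-2}-1\equiv-2d_ih+2d_i^2h^2\pmod{h^3}$.

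Put $Y=E_1B_1$. Then $Y_{ii}=1-q_i^2$ and $Y\equiv-2h\Delta\pmod{h^2}$, where $\Delta$ is triangular in the chosen ordering and $\Delta+\Delta^\top=B_0$. By \eqref{C} and \eqref{F}, the coefficient of $z$ in $\log\zeta$ is congruent to $q^{-2g}(Y-gYB_0^{-1}Y)$ modulo $h^3$. Comparing the terms of order $h^2$ gives
\[
g\,(\Delta B_0^{-1}\Delta^\top)_{ii}=d_i^2.
\]
For the last vertex $i$ this reads $g(B_0^{-1})_{ii}=1$. But $g\geq2d_i$. Also $(B_0^{-1})_{ii}>1/(2d_i)$, because $B_0$ is positive definite and $i$ has a neighbour. This is a contradiction.
\end{proof}

\section{Deformations of W--algebras}

Fix any BRST operator for the twist of Theorem \ref{brst}. By Lemma \ref{pair}, it defines $H_h^\bullet(M)$ for all $M\in\mathcal O_k$.

\subsection{Vanishing at all levels}

\begin{theorem}\label{van}
Let $k\in\C$, and let $M\in\mathcal O_k$ have $\g$--integrable reduction. Then $H_h^n(M)=0$ for $n\neq0$, and $H^0_h(M)$ is flat with reduction $H^0_{DS}(\bar M)$.
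\end{theorem}

\begin{proof}
The reduction of $C(M)$ is the Drinfeld--Sokolov complex of $\bar M$. Apply Proposition \ref{W}(a) and Lemma \ref{flat}(b).
\end{proof}

\subsection{Resolutions and screening operators for deformed W--algebras}

Let $\beta=k+g\ne0$ and $t=q^\beta$. We recall the definitions of \cite[Sects.~2, 3]{FR}. Put $b_{ii}(q,t)=[d_i](q_it^{-1}+q_i^{-1}t)$, and $b_{ij}(q,t)=[b_{ij}]$ for $i\neq j$. The Heisenberg algebra has the relations
\begin{equation}\label{FRheis}
[a_i[n],a_j[m]]=\frac{\delta_{n+m,0}}n(q^n-q^{-n})(t^n-t^{-n})\,b_{ij}(q^n,t^n).
\end{equation}
With $t_+=q_i$ and $t_-=t$, the screening currents on the vacuum Fock module are
\[
S_i^\pm(z)=\no{\exp\Bigl(\pm\sum_{n\ne0}\frac{a_i[n]}{t_\pm^n-t_\pm^{-n}}z^{-n}\Bigr)}
\]
times a shift of the highest vector. The current $S_i^-(z)$ shifts $a_j[0]$ by $b_{ij}$, and $S_i^+(z)$ shifts it by $-\beta b_{ij}/d_i$. The screening operators are $S_i^\pm={\rm Res}_z\,S_i^\pm(z)$.

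Over $R$ we use the generators $\mathsf a_i[n]=a_i[n]/2h$ for $n\neq0$, and $\mathsf a_i[0]=a_i[0]$. On $\pi_\lambda$ we put $a_i[0]=-(\lambda,\alpha_i)$.

\begin{theorem}\label{fock}
Let $k\neq-g$. Then $H_h^n(W_h(\lambda))=0$ for $n\neq0$, and $H^0_h(W_h(\lambda))=\pi_\lambda$ is a Fock module over \eqref{FRheis}. This action is induced by operators on $W_h(\lambda)$ commuting with the currents \eqref{left}. The map $\mathcal S_i$ induces a unit multiple of $S_i^-$.
\end{theorem}

\begin{proof}
Put $T=\exp(\sum_{r\geq0}D_{-r}^\top F_rB_r^{-1}a_r)$. This operator preserves weights and is congruent to $1$. For $r\geq0$ we have
\begin{align*}
Tx_i(u)T^{-1}&=x_i(u)\exp\Bigl(\sum_{s\geq0}(B_sF_sB_s^{-1}a_s)_iu^{-s}\Bigr),\\
TD_rT^{-1}&=D_r-C_rF_rB_r^{-1}a_r.
\end{align*}
By \eqref{F}, it follows that $T(e_i^0(u)\otimes1)T^{-1}=e_i(u)$. So $T$ identifies $C(W_h(\lambda))$ with the completed tensor product of $C(S_h)$ and $\pi_\lambda$. Lemma \ref{HS} now gives the cohomology. The action of $a_{i,r}$ on it is induced by $Ta_{i,r}T^{-1}$, which commutes with the $e_j(u)$.

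Next, \eqref{Dy} and the definition of $V_i(u)$ give
\begin{align*}
T^{-1}V_i(u)T&=\exp\Bigl(\sum_{r\geq0}(D_{-r}^\top F_r)_iu^r\Bigr)V_i(u),\\
T^{-1}y_i(u)T&=y_i(u)\exp\Bigl(-\sum_{r\geq0}q^{-2gr}(B_rF_rB_r^{-1}a_r)_iu^{-r}\Bigr).
\end{align*}
Let $V_i'(u)$ be $V_i(u)$ multiplied on the right by the last exponential. Then $T^{-1}\mathcal S_iT$ is the constant term of $e_i^\sharp(u)\otimes V'_i(u)$. By Lemma \ref{HS} it induces $c_i\,{\rm Res}_uV_i'(u)$.

The commutator of the annihilation exponent of $V_i'(u)$ with the creation exponent of $V'_j(v)$ is $-\sum_{r>0}\Gamma_{r,ij}(v/u)^r$, where
\[
\Gamma_r=q^{-2gr}(\tau_r^{-1}B_r-B_rF_r)=\frac{\e B_r}{t^{2r}-1}-\ell_r.
\]
By \eqref{zeta}, $r\ell_{r,ii}=q_i^{-2r}-1$. For $i\neq j$, $r\ell_{r,ij}$ equals $q^{-rb_{ij}}-q^{rb_{ij}}$ if $i<j$, and $0$ if $i>j$. Therefore
\[
r\Gamma_{r,ii}=\frac{(q_i^r-q_i^{-r})(q_i^rt^{-r}+q_i^{-r}t^r)}{t^r-t^{-r}},\qquad r\Gamma_{r,ij}=t^{\pm r}\,\frac{q^{rb_{ij}}-q^{-rb_{ij}}}{t^r-t^{-r}},
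\]
with the sign $+$ for $i<j$ and $-$ for $i>j$.

The Dynkin diagram is a tree, so there are integers $o_i$ with $o_i-o_j=1$ for all adjacent $i<j$. Then, for all $i$ and $j$,
\[
\Gamma_{r,ij}=t^{r(o_i-o_j)}\,\frac{(q^r-q^{-r})\,b_{ij}(q^r,t^r)}{r\,(t^r-t^{-r})}.
\]
Define $a_i[n]$, $n\neq0$, by equating the exponents in $V_i'(u)=S_i^-(t^{-o_i}u)$. The last formula says exactly that \eqref{FRheis} holds. Since $\mathsf a_i[n]\equiv-a_{i,n}\pmod h$, these operators make $\pi_\lambda$ a Fock module. Finally, ${\rm Res}_uV_i'(u)=t^{o_i}S_i^-$.
\end{proof}

\begin{theorem}\label{res}
{\rm(a)} For $k\neq-g$, the module $H_h^0(V_h(0))$ embeds in $\bigcap_i\ker S_i^-\subset\pi_0$.

{\rm(b)} For $k\notin\Q$ and dominant integral $\lambda$ there is an exact sequence
\[
0\to H^0_h(V_h(\lambda))\to\pi_\lambda\to\bigoplus_{\ell(w)=1}\pi_{w\cdot\lambda}\to\bigoplus_{\ell(w)=2}\pi_{w\cdot\lambda}\to\cdots .
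\]
For $\lambda=0$ the first differential is $S^-=(S_1^-,\dots,S_l^-)$, up to units. In particular $H_h^0(V_h(0))=\bigcap_i\ker S_i^-$.
\end{theorem}

\begin{proof}
(a) The highest vector of $W_h(0)$ is killed by all $x^-_{i,0}$, so there is a map $V_h(0)\to W_h(0)$. Its image is killed by the $\mathcal S_i$. The induced map on $H^0_h$ is injective modulo $h$ by Proposition \ref{W}(b), and is therefore injective.

(b) Apply the exact functor $C$ to the resolution of Proposition \ref{bgg}. By Theorem \ref{fock}, the resulting complex of Fock modules computes $H_h^\bullet(V_h(\lambda))$. By Theorem \ref{van} this cohomology lies in degree $0$.
\end{proof}

\begin{corollary}\label{char}
Let $q,t$ be independent variables, and let $m_1,\dots,m_l$ be the exponents of $\g$. Over $\Q(q,t)$, the space $\bigcap_i\ker S_i^-\subset\pi_0$ has character $\prod_{i=1}^l\prod_{n>m_i}(1-z^n)^{-1}$.
\end{corollary}

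\begin{proof}
For irrational $\beta$, the substitution $q=e^h$, $t=e^{\beta h}$ embeds $\Q(q,t)$ in $\C((h))$. So it preserves the rank of $S^-$ in each degree. By Theorems \ref{van} and \ref{res}, the kernel has the character of $W_k(\g)$, which is the stated product \cite{FF1}.
\end{proof}

\subsection{The fields of the Frenkel--Reshetikhin algebra}

Put $\mathsf a_i(z)=\sum_n\mathsf a_i[n]z^{-n}$. Let $\mathcal V$ be the $h$--adic completion of the space of normally ordered polynomials in the currents $(z\partial_z)^m\mathsf a_i(z)$, $m\geq0$. It contains the fields $Y_i(zq^at^b)^{\pm1}$ of \cite{FR}, their derivatives with respect to $z\partial_z$, and the normally ordered products of these.

\begin{definition}
The space ${\bf W}_{q,t}(\g)$ consists of the fields in $\mathcal V$ which commute with all the operators $S_i^\pm$ on $\pi_0$.
\end{definition}

This is the $h$--adic form of the definition in \cite[Sect.~3.3]{FR}. We identify $\bar{\mathcal V}$ with $\bar\pi_0$ through the state--field correspondence $v\mapsto Y(z^{L_0}v,z)$, where $L_0$ is the oscillator degree.

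\begin{theorem}\label{fields}
Let $k\notin\Q$. Then ${\bf W}_{q,t}(\g)$ is flat, with reduction $W_k(\g)\subset\bar\pi_0$. The coefficients of $P(z)v_0$, for $P\in{\bf W}_{q,t}(\g)$, span $H_h^0(V_h(0))$.
\end{theorem}

\begin{proof}
For all $n\in\mathbb Z$ we have $[\mathsf a_j[n],S_i^\pm(w)]=\phi(n)w^nS_i^\pm(w)$, where $\phi\in\C[n][[h]]$ depends on $i$, $j$ and the sign. So, to each order in $h$, the two contractions of $\mathsf a_j(z)$ with $S_i^\pm(w)$ are expansions of one rational function of $w/z$, with a pole only at $w=z$. Also $z\partial_zS_i^\pm(z)$ is the normally ordered product of $S_i^\pm(z)$ with an element of $\mathcal V$. Wick's theorem therefore gives $R$--linear maps $\sigma_i^\pm:\mathcal V\to\mathcal V$ such that
\[
[S_i^\pm,P(z)]=z\,\no{\sigma_i^\pm(P)(z)\,S_i^\pm(z)}.
\]

Modulo $h$, the maps $\sigma_i^\pm$ are the undeformed screening operators. Let $P'\in\mathcal V$, and let $x=\sum_dx_d$ be the state corresponding to $\bar P'$ in the target of $\bar S_i^\pm$, decomposed by degree. Then
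\begin{equation}\label{state}
\no{P'(z)S_i^\pm(z)}\,v_0\equiv\sum_dz^de^{zL_{-1}}x_d\pmod h.
\end{equation}
In particular the left side vanishes only for $P'=0$.

\emph{Lifting fields.} Let $P\in\mathcal V$ reduce to an element of $W_k(\g)=\ker\bar S^-$. Suppose that $\sigma_i^-(P)=h^nP_i'$ for all $i$, with $n\geq1$. Since $S^-v_0=0$,
\[
S^-P(z)v_0=h^nz\,\bigl(\no{P_i'(z)S_i^-(z)}\,v_0\bigr)_{i=1}^l.
\]
The image of $S^-$ is $h$--saturated, since by Theorem \ref{res}(b) it is the kernel of the next differential. So the coefficients of the vector on the right, without the factor $h^n$, lie in this image.

The image of $\bar S^-$ is stable under $L_{-1}$. By \eqref{state} and induction on $d$, the state corresponding to $(\bar P_i')_i$ therefore equals $\bar S^-v$ for some $v$. Subtract from $P$ a lift of $v$ multiplied by $h^n$. This replaces $n$ by $n+1$. In the limit we obtain a field with the same reduction as $P$ which commutes with all the $S_i^-$.

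\emph{The operators $S_i^+$.} We claim that $\ker S_i^-\subset\ker S_i^+$ on $\pi_0$. The space $\pi_0$ is the tensor product of the Fock space of the $\mathsf a_i[n]$ with that of their commutant, and $S_i^\pm$ act on the first factor. So we may assume that $\g=\mathfrak{sl}_2$, with parameters $q_i$ and $t$.

The deformed Virasoro field $T_1(z)$ commutes with $S^+$ and $S^-$ \cite[Theorem 3]{FR}. Modulo $h$, the field $(T_1(z)-2)/h^2$ is a nonzero multiple of $Y(z^{L_0}\omega,z)$ plus a constant, where $\omega$ is the Virasoro vector \cite{SKAO}. For irrational $\beta$ the space $\ker\bar S^-=W_k(\mathfrak{sl}_2)$ is generated from $v_0$ by the Virasoro algebra. By Nakayama's lemma, $\ker S^-$ is generated from $v_0$ by the coefficients of $(T_1(z)-2)/h^2$. So it lies in $\ker S^+$, as claimed.

If $P$ commutes with $S_i^-$, then the coefficients of $P(z)v_0$ lie in $\ker S_i^-$. Hence $[S_i^+,P(z)]v_0=0$, and $\sigma_i^+(P)=0$ by \eqref{state}. Thus ${\bf W}_{q,t}(\g)=\bigcap_i\ker\sigma_i^-$. This is a closed saturated submodule of $\mathcal V$, and we have shown that its reduction is $W_k(\g)$.

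Finally, the coefficients of $P(z)v_0$ lie in $\bigcap_i\ker S_i^-=H^0_h(V_h(0))$, and they span this module modulo $h$. Its graded pieces have finite rank, so they span it.
\end{proof}

Theorems \ref{brst}, \ref{van}, \ref{fock}, \ref{res} and \ref{fields} together prove the Main Theorem.

\end{document}
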